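# All eigenvalues of a sparse matrix, faster than matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all eigenvalues of an arbitrary complex $n\times n$ matrix with $O(n)$ nonzero entries, with inverse-polynomial backward error, in $O(n^{11/5+\eta})$ bit operations for every $\eta>0$. The best previous bound, even for symmetric matrices, was the dense bound $n^{\omega+o(1)}$, now $n^{9/4+o(1)}$. Our exponent is $(3\omega-4)/(\omega-1)$, which is below $\omega$ whenever $\omega>2$.

## 1. Introduction

Can the whole spectrum of a sparse matrix be computed to high accuracy faster than that of a dense one? This is the eigenvalue counterpart of the question that Peng and Vempala [PV] answered for linear systems. We count bit operations. Let $N$ be the number of nonzero entries and $\omega$ the exponent of matrix multiplication, so $\omega\le 9/4$ [OAI].

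**Previous results.**

- Banks, Garza-Vargas, Kulkarni and Srivastava [BGKS] compute all eigenvalues of any matrix, with backward error $\varepsilon$, in $n^{\omega+o(1)}\operatorname{polylog}(1/\varepsilon)$ bit operations. For Hermitian matrices, Shah [Sh] reduced the precision and Sobczyk [So] removed the randomness. The exponent remains $\omega$.
- Lanczos-type methods use $O(nN)$ exact arithmetic operations, but on numbers with at least about $n$ bits.
- Spectral density estimation exploits sparsity, at a cost polynomial in $1/\varepsilon$ [BKM].
- One polynomially conditioned sparse *linear system* can be solved faster than matrix multiplication [PV, Nie]. Kelner [Kel] recently achieved $\tilde O(nN)$. One such solve per eigenvalue would cost $n^2N$.

To my knowledge, no bound polynomially below $n^\omega$ was known for the full spectrum at arbitrary inverse-polynomial accuracy, even for bounded-degree graphs.

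**Theorem 1.** Fix $w\in(\omega,5/2)$ and $\eta>0$. There is a randomized algorithm with the following guarantee. Its input is $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and at most $N$ nonzero entries, where $n\le N\le n^{w-1}$, together with $\varepsilon\in[2^{-n^{1/4}},1/2]$. It uses
$$O\big(n^{2+\eta}\,N^{(w-2)/(w-1)}\log^3(1/\varepsilon)\big)$$
bit operations. With probability $1-O(1/n)$, its output is the list of eigenvalues of a matrix $A+E$ with $\|E\|\le\varepsilon$.

No symmetry, eigenvalue gap or condition number is assumed. Taking $w$ near $9/4$ gives $n^{2+\eta}N^{1/5}$. This beats $n^{9/4}$ whenever $N$ is polynomially smaller than $n^{5/4}$.

**Corollary 2.** Let $\|A\|\le 1$, $N=n^{1+o(1)}$ and $\varepsilon\ge n^{-O(1)}$. With probability $1-O(1/n)$, in $O(n^{11/5+\eta})$ bit operations one can compute:

1. all eigenvalues of $A$ within $\varepsilon$, if $A$ is Hermitian;
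2. all singular values of $A$ within $\varepsilon$;
3. $\det A$ with relative error $\varepsilon$, if $\sigma_{\min}(A)\ge n^{-O(1)}$.

### The method and its sources

For $n=ms$ and $G\in\mathbb C^{n\times s}$, write
$$K(G,C)=[\,G\ \ CG\ \cdots\ C^{m-1}G\,].$$
Van Suijlekom [vS, §3], building on Freund and Huckle, computes K-theoretic invariants from two facts. First, if $C$ preserves a Hermitian form $\Gamma$, then $K^*\Gamma K$ is block Toeplitz. Second, the pairs $(G,C)$ with singular $K$ form a thin algebraic set that can be avoided.

We use a quantitative version of the second fact, and one of our steps resembles the first. We construct a form that $C$ preserves up to rank $O(s)$. Its Gram matrix in the Krylov basis is structured, so we can quickly rewrite $C$ in that basis as a diagonal matrix plus a matrix of rank $s$. A random $G$ stays far from the singular set, so $\tilde O(m)$ bits of precision suffice.

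Block Krylov compression and its cost trade-off are due to Eberly et al. [EGGSV], Peng–Vempala and Nie. It does not by itself give the eigenvalues. Passing to the characteristic polynomial calls for about $n$ bits of precision, and one $s\times s$ product at that precision is already too expensive.

The new step is to **round the compressed matrix and compress it again** with a smaller block size, until $s=1$. The precision grows like $n/s$, but a stage costs about $n^2s^{w-2}$, which decreases with $s$. Each stage acts on a highly nonnormal matrix. We therefore need a Krylov bound for such matrices and for all block sizes (Lemma 7).

## 2. Conventions and quoted results

Norms are spectral or Euclidean unless marked otherwise. Constants may depend on $w$ and $\eta$, and $\tilde O$ hides powers of $\log n$. We may assume that $n$ is large. Numbers are in binary fixed point, and only $O(\log(n/\varepsilon))$ bits of each input entry are read.

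On $p$-bit numbers, an $s\times s$ matrix product costs $\tilde O(s^wp)$. A Toeplitz matrix–vector product or Fourier transform of length $k$ costs $\tilde O(kp)$. Roots of unity and Gaussian samples cost $\tilde O(p)$ each. We also use three published results.

**Inversion [DDH, §3].** Let $M$ be $s\times s$ with $\|M\|,\|M^{-1}\|\le2^L$ and $L\ge\log s$. Then $M^{-1}$ can be computed within $2^{-L}$ in $\tilde O(s^wL)$ bit operations.

**Root finding [Pan].** Let $\chi$ be monic of degree $n$ with all roots in the unit disc, and let $b\ge n\log_2 n$. In $\tilde O(nb)$ bit operations one can find $z_1,\dots,z_n$ with $\|\chi-\prod_j(z-z_j)\|_1\le2^{-b}\|\chi\|_1$. The norm is that of the coefficient vector.

**Sparse starting blocks [Nie, Theorem 1.10].** There is an absolute constant $c$ such that the following holds. Let $m\mid n$, $n>cm^2\log n+1$ and $0<\alpha\le n^{-\log n}$. Let $A_1,\dots,A_m$ be real $n\times n$ matrices of norm at most $1$ such that
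$$\sigma_{n-k+1}\Big(\sum_{i\le k}x_iA_i\Big)\ge\alpha^k\qquad\text{for all }k\le m\text{ and all unit }x\in\mathbb R^k.$$
Let $G$ be $n\times(n/m)$ with independent entries, each standard Gaussian with probability $h/n$ and zero otherwise, where $h\ge cm\log n\log(1/\alpha)$. Then $\sigma_n[A_1G\ \cdots\ A_mG]>\alpha^{500m}$ with probability at least $1-\alpha$.

## 3. Random points stay away from hypersurfaces

Bounding condition numbers through the distance to an algebraic set goes back to Smale and Demmel. We need a version for real grid points and complex zeros.

**Lemma 3.** Let $f\in\mathbb C[x_1,\dots,x_k]$ be nonzero of degree at most $d$, where $d\ge1$. Let $0<\delta<1$ and $r=(\delta/(6kd))^3$. Choose $x$ uniformly from $(2^{-p}\mathbb Z\cap[-1,1))^k$, where $2^{-p}\le r$. With probability at least $1-\delta$, $f$ has no zero $z\in\mathbb C^k$ with $\|z-x\|_\infty\le r$.

*Proof.* First let $x$ be uniform on $[-1,1)^k$, and put $\rho=(\delta/(6kd))^2$. Let $\nu_j$ be the normalized $L^2$ norm of
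$$(\theta_1,\dots,\theta_j)\mapsto f(x_1+\rho e^{\mathrm i\theta_1},\dots,x_j+\rho e^{\mathrm i\theta_j},x_{j+1},\dots,x_k).$$
Thus $\nu_0=|f(x)|$, which is almost surely positive.

Fix all coordinates except $x_j$. There is a polynomial $v$ of degree at most $d$, with values in a finite-dimensional Hilbert space, such that $\nu_{j-1}=\|v(x_j)\|$ and $\nu_j\le\max_{|u|=\rho}\|v(x_j+u)\|$. For a standard complex Gaussian vector $\xi$ we have $\log\|v\|=\mathbb E_\xi\log|\langle v,\xi\rangle|+\text{const}$. Factoring the scalar polynomial $\langle v(t),\xi\rangle$ over its roots $a$ gives
$$\log\frac{\nu_j}{\nu_{j-1}}\le\mathbb E_\xi\sum_a\log\Big(1+\frac{\rho}{|x_j-a|}\Big)\le\mathbb E_\xi\sum_a\sqrt{\frac\rho{|x_j-a|}}.$$
The mean over $x_j$ is at most $2d\sqrt\rho$. Hence $\mathbb E\log(\nu_k/\nu_0)\le\delta/3$. Since $\nu_k\ge\nu_0$, Markov's inequality gives $\nu_k^2\le2\nu_0^2$ with probability at least $1-\delta$.

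Write $f(x+y)=\sum_\beta f_\beta y^\beta$. On this event, $\sum_{\beta\ne0}|f_\beta|^2\rho^{2|\beta|}\le|f(x)|^2$. For $\|y\|_\infty\le\rho/(2\sqrt k)$, Cauchy–Schwarz gives
$$|f(x+y)-f(x)|^2\le|f(x)|^2\big((1-\tfrac1{4k})^{-k}-1\big)\le|f(x)|^2/3.$$
So $f(x+y)\neq0$. Finally, round $x$ down to the grid and use $2r\le\rho/(2\sqrt k)$. ∎

## 4. Preparing the matrix

We first perturb $A$ so that its eigenvalues are separated and well conditioned, while keeping matrix–vector products cheap. This is "pseudospectral shattering" [BGKS]. A sparse version is due to Shah, Srivastava and Zeng [SSZ]. We derive the version we need from Lemma 3, using a low-rank test in the style of Forbes and Shpilka [FS].

**Lemma 4.** There are explicit $P,Q\in\mathbb Z^{q\times n}$ of norm $n^{O(1)}$, with $q=O(n^{1+\eta})$, such that:

1. $P$ and $Q^T$ can be applied with $O(n^{1+\eta})$ additions and multiplications by bounded integers;
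2. the family $Q^T\operatorname{diag}(x)P$ contains all diagonal matrices;
3. $\max_t|(PYQ^T)_{tt}|\ge n^{-O(1)}\|Y\|$ whenever $\operatorname{rank}Y\le2$.

*Proof.* Fix an integer $d\ge4^{1/\eta}$. Identify $Y\in\mathbb C^{d\times d}$ with $Y(x,y)=\sum_{0\le a,b<d}Y_{ab}x^ay^b$.

If $Y$ has rank one, then $Y(x,x)\not\equiv0$. Suppose $Y=f_1(x)g_1(y)+f_2(x)g_2(y)$ has rank two and $Y(x,x)\equiv Y(x,2x)\equiv0$. Then $g_1(x)g_2(2x)=g_1(2x)g_2(x)$. So $g_1/g_2$ is invariant under $x\mapsto2x$ and hence constant, a contradiction.

Thus the $4d$ numbers $Y(t,t)$ and $Y(t,2t)$, for $1\le t\le2d$, do not all vanish. They form the diagonal of $P_0YQ_0^T$ for integer matrices $P_0,Q_0$. By compactness, this diagonal has norm at least $c_d\|Y\|_F$ whenever $\operatorname{rank}Y\le2$, with $c_d>0$.

The same bound holds for $P_0^{\otimes k},Q_0^{\otimes k}$ with constant $c_d^k$, by induction on $k$. Indeed, each $d\times d$ block of $Y$ has rank at most two, and so does each contraction $(I\otimes u^T)Y(I\otimes v)$.

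Take $k=\lceil\log_dn\rceil$, keep the first $n$ columns, and append the rows of $I_n$ to both matrices. Applying the tensor factors one at a time costs $O((4d)^k)=O(n^{1+\eta})$. ∎

Round $A$ to $A_0$ with $\|A_0-A\|\le\varepsilon/4$. Put $E(x)=\sigma Q^T\operatorname{diag}(x)P$. Here $\sigma=\varepsilon n^{-O(1)}$ is a power of two chosen so that $\|E(x)\|\le\varepsilon/4$ whenever $\|x\|_\infty\le2$.

**Lemma 5.** Choose $x$ as in Lemma 3, with $k=q$, $d=n^2$ and $\delta=1/n$. With probability at least $1-1/n$, the matrix $A_1=A_0+E(x)$ has eigenvalue gaps at least $(\varepsilon/n)^{O(1)}$, and an eigenvector matrix $V_1$ with $\|V_1^{\pm1}\|\le(n/\varepsilon)^{O(1)}$.

*Proof.* The discriminant of the characteristic polynomial of $A_0+E(z)$ has degree at most $n^2$ in $z$. It is nonzero, because $E(z)$ can be a diagonal matrix with widely separated entries. By Lemma 3 we may assume it has no zero on a polydisc of radius $r=n^{-O(1)}$ about $x$.

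On this polydisc the eigenvalues $\lambda_i(z)$ are holomorphic, distinct, and of modulus less than $2$. If $\Pi_i$ are the spectral projectors of $A_1$, then
$$\partial_t\lambda_i(x)=\sigma\,(P\Pi_iQ^T)_{tt}.$$
Cauchy's estimate bounds this by $2/r$, so Lemma 4 gives $\|\Pi_i\|\le n^{O(1)}/\sigma$. Choose $V_1$ with unit columns. The rows of $V_1^{-1}$ then have norms $\|\Pi_i\|$, which proves the second claim.

For $i\ne j$, let $g=\lambda_i-\lambda_j$. The function $\log(4/g)$ is holomorphic with positive real part. Carathéodory's inequality gives
$$|\partial_tg(x)|\le\frac2r|g(x)|\log\frac4{|g(x)|}\le\frac4r|g(x)|^{1/2}.$$
But $\Pi_i-\Pi_j$ has rank two and norm at least $1$. By Lemma 4, $|\partial_tg(x)|\ge\sigma n^{-O(1)}$ for some $t$. This proves the gap bound. ∎

**Normalization.** Let $\bar n$ be the least power of two that is at least $n$. Extend $A_1$ to dimension $\bar n$ by diagonal entries $3+j/\bar n$, for $0\le j<\bar n-n$. Add $4\mathrm iI$, divide by $32$, and call the result $C_0$. From now on we write $n$ for $\bar n$.

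Then $\|C_0\|\le1/4$, and all eigenvalues of $C_0$ have imaginary part at least $1/16$. Choose an integer
$$\ell=\Theta(\log(1/\varepsilon)+\log^2n)$$
with a sufficiently large constant. The eigenvalue gaps of $C_0$ are at least $n2^{-\ell}$, and $C_0$ has an eigenvector matrix $V$ with $\|V^{\pm1}\|\le2^\ell$.

*It suffices to approximate the eigenvalues of $C_0$ within $n2^{-\ell}$.* Indeed, undo the affine map and discard the values of modulus above $5/2$. The remaining values $z_i$, suitably ordered, satisfy $\|V_1\operatorname{diag}(z_i)V_1^{-1}-A_1\|\le\varepsilon/2$. Also $\|A_1-A\|\le\varepsilon/2$.

**Definition.** For $L\ge\ell$, a matrix is *$L$-regular* if it equals $V\operatorname{diag}(\lambda_i)V^{-1}$ with
$$|\lambda_i|\le\tfrac12,\qquad|\lambda_i-\lambda_j|\ge2^{-\ell}\ \ (i\ne j),\qquad\|V^{\pm1}\|\le2^L.$$

**Lemma 6.** Let $C$ be $L$-regular and $\|\tilde C-C\|\le2^{-10L}$. Then the eigenvalues of $\tilde C$ match those of $C$ within $2^{-\ell}$, and $\tilde C$ has an eigenvector matrix with $\|\tilde V^{\pm1}\|\le2^{L+1}$.

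*Proof.* We have $V^{-1}\tilde CV=\operatorname{diag}(\lambda_i)+Z$ with $\|Z\|\le2^{-8L}$. By Bauer–Fike and continuity, exactly one eigenvalue lies within $\|Z\|$ of each $\lambda_i$. Integrating the resolvent over $|z-\lambda_i|=2^{-L-1}$ shows that its projector $\tilde\Pi_i$ is within $2^{2-7L}$ of $e_ie_i^T$. So the matrix with columns $\tilde\Pi_ie_i$ is within $1/2$ of $I$. Multiply it on the left by $V$. ∎

## 5. Conditioning of Krylov matrices

The next lemma is a quantitative form of the simple-spectrum case of [vS, Proposition 3.6]. Related bounds for Gaussian starting blocks appear in [PV, Nie, CEMMR].

**Lemma 7.** Let $C$ be $L$-regular and $n=ms$. Choose the entries of $G\in\mathbb R^{n\times s}$ as in Lemma 3, with $k=ns$, $d=n$ and $\delta=1/n$. With probability at least $1-1/n$,
$$\sigma_n(K(G,C))\ge2^{-O(L+m\ell)}.$$

*Proof.* Let $g_i$ be the rows of $V^{-1}G$. Identify $y\in(\mathbb C^s)^m$ with the vector polynomial $y(z)=\sum_{k<m}y_kz^k$. Then
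$$(V^{-1}Ky)_i=g_i\,y(\lambda_i).\tag{1}$$

If the $g_i$ are the standard basis vectors, each used $m$ times, then $V^{-1}K$ is a permuted direct sum of nonsingular Vandermonde matrices. So $\det K$ is a nonzero polynomial of degree $n$ in $G$. By Lemma 3, with probability at least $1-1/n$ the following holds for some $\tau=2^{-L}n^{-O(1)}$:

> (∗) $K$ stays nonsingular when each $g_i$ is changed by a complex vector of norm at most $\tau$.

In particular $\tau<\|g_i\|\le n2^L$. We show that a very small singular value would contradict (∗).

Put $\beta_m=m2^{(\ell+1)m}$. Lagrange interpolation gives:

> (∗∗) A vector polynomial of degree less than $m$ that has norm at most $t$ at $m$ of the eigenvalues has norm at most $\beta_mt$ on the closed unit disc.

Take a unit vector $y$ with $\|Ky\|=\mu:=\sigma_n(K)$. By (1), $|g_iy(\lambda_i)|\le2^L\mu$ for all $i$. Let $S$ consist of the $m$ indices with smallest $\|y(\lambda_i)\|$. By Parseval, $\max_{|z|=1}\|y(z)\|\ge1$. So (∗∗) gives $\|y(\lambda_i)\|\ge1/\beta_m$ for $i\notin S$.

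Let $u$ be the vector polynomial of degree less than $m$ with
$$u(\lambda_i)=g_i^*\,\frac{g_iy(\lambda_i)}{\|g_i\|^2}\qquad(i\in S).$$
On the unit disc, $\|u\|\le\theta:=\beta_m2^L\mu/\tau$. If $\theta>1/(2\beta_m)$, the claimed bound on $\mu$ follows.

Otherwise $y'=y-u$ is nonzero, and $g_iy'(\lambda_i)=0$ for $i\in S$. For $i\notin S$,
$$\|y'(\lambda_i)\|\ge\frac1{2\beta_m},\qquad|g_iy'(\lambda_i)|\le2^L(\mu+n\theta).$$
So a change in $g_i$ of norm at most $2\beta_m2^L(\mu+n\theta)$ makes $g_iy'(\lambda_i)=0$. After these changes $K$ is singular, by (1). Hence (∗) forces $2\beta_m2^L(\mu+n\theta)>\tau$, which again gives the bound. ∎

The first stage of the algorithm also needs a *sparse* block on the left.

**Lemma 8.** Let $n=ms$ with $m=O(n^{1/3})$. In $\tilde O(n^2\ell^2)$ bit operations one can sample $U\in\mathbb C^{2s\times n}$ with $O(m\ell)$-bit entries such that, with probability $1-O(1/n)$, $U$ has $\tilde O(n\ell)$ nonzero entries, $\|U\|\le n^{O(1)}$, and
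$$\sigma_n(K(U^T,C_0^T))\ge2^{-O(m\ell)}.$$

*Proof.* Let $B$ be $C_0$ viewed as a real operator on $\mathbb R^{2n}$. It is unitarily similar to $C_0\oplus\overline{C_0}$. The spectrum of $C_0$ lies in $\operatorname{Im}z\ge1/16$, so $B$ is $\ell$-regular.

Let $y$ be a scalar polynomial of degree less than $k$ with unit coefficient vector. By (∗∗), $|y|\ge1/\beta_k$ at all but $k-1$ eigenvalues of $B$. Therefore
$$\sigma_{2n-k+1}(y(B^T))\ge2^{-2\ell}/\beta_k\ge2^{-4\ell k}.$$
Apply Nie's theorem in dimension $2n$, with $A_i=(B^T)^{i-1}$, $\alpha=2^{-4\ell}$, and a power of two $h=\Theta(m\ell\log n)$. Its size conditions hold, and $h\le 2n$, because $m=O(n^{1/3})$ and $\ell=O(n^{1/4})$.

Split the resulting $2n\times2s$ matrix into upper and lower halves $G_1,G_2$, and set $U=G_1^T-\mathrm iG_2^T$. Since $\operatorname{Re}(Uv)=G_1^T\operatorname{Re}v+G_2^T\operatorname{Im}v$,
$$\sum_{k<m}\|UC_0^kv\|^2\ge\alpha^{1000m}\|v\|^2\qquad(v\in\mathbb C^n).$$
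Standard tail bounds give the sparsity and norm claims. Rounding to $O(m\ell)$ bits preserves the lower bound up to a constant factor. ∎

## 6. Compression

Let $n=ms$, with $m$ and $s$ powers of two. For $0\le j<m$ put
$$c_j=e^{\pi\mathrm i(2j+1)/m},\qquad b_j=2c_j,\qquad D=\operatorname{diag}(b_jI_s),\qquad J=[I_s\ \cdots\ I_s].$$

We will multiply by matrices whose blocks are $X_iY_j/(ac_i-a'c_j)$. Here $a\neq a'$ are positive constants, $X_i$ and $Y_j$ have dimensions $O(s)$, and $i,j$ range over intervals of length $k$. The scalar matrix $(1/(ac_i-a'c_j))$ is Toeplitz times diagonal. So a product with $O(s)$ vectors, on either side, takes $O(k)$ block products and $O(s^2)$ Toeplitz products. At precision $p$ it costs
$$\tilde O(ks^wp).\tag{2}$$

The following solver uses the Schur complement recursion of Morf and Bitmead–Anderson, in Cardinal's form for Cauchy-like matrices (see [Pan2]). We include the precision analysis.

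**Lemma 9.** Let $L\ge\log n$, and let $M$ be Hermitian with $2^{-L}I\preceq M\preceq2^LI$. Suppose
$$\tfrac14DM-MD=XY,$$
where $X$ has $O(s)$ columns. Let $B\in\mathbb C^{n\times s}$, and let $\|X\|,\|Y\|,\|B\|\le2^L$. Given $X,Y,B$ to $O(L\log n)$ bits, one can compute $M^{-1}B$ within $2^{-L}$ in $\tilde O(ms^wL)$ bit operations.

*Proof.* Any pair $\xi=(X,Y)$, indexed by an interval of blocks, defines a matrix $M(\xi)$ with blocks $X_iY_j/(b_i/4-b_j)$. Put
$$\Phi(\xi)=(\hat X,\hat Y)=\big(M(\xi)^{-1}X,\ YM(\xi)^{-1}\big).$$
Multiplying the displacement equation by $M(\xi)^{-1}$ on both sides gives
$$(M(\xi)^{-1})_{ij}=\hat X_i\hat Y_j/(b_j/4-b_i).\tag{3}$$
By (2), it suffices to compute $\Phi$.

For one block, use dense inversion. Otherwise split the interval into halves and compute:

1. $(\hat X_1,\hat Y_1)=\Phi(X_1,Y_1)$;
2. $X_S=X_2-M_{21}\hat X_1$ and $Y_S=Y_2-\hat Y_1M_{12}$;
3. $(\hat X_S,\hat Y_S)=\Phi(X_S,Y_S)$;
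4. $\hat X=\begin{bmatrix}\hat X_1-M_{11}^{-1}M_{12}\hat X_S\\ \hat X_S\end{bmatrix}$ and $\hat Y=[\,\hat Y_1-\hat Y_SM_{21}M_{11}^{-1},\ \ \hat Y_S\,]$.

In step 4, $M_{11}^{-1}$ is applied through (3). Direct expansion shows that $S=M_{22}-M_{21}M_{11}^{-1}M_{12}$ satisfies $\frac14D_2S-SD_2=X_SY_S$. So the recursion is block Gaussian elimination. It is valid whenever $M(\xi)$ and $M_{11}$ are invertible. By (2), it costs $\tilde O(ms^wp)$ at precision $p$.

*Precision.* In the exact run, the input $\xi_I$ at an interval $I$ is obtained from $\begin{bmatrix}M&X\\Y&0\end{bmatrix}$ by eliminating all blocks before $I$ and restricting to $I$. This is a single Schur complement of the original matrix. So, uniformly in $I$,
$$\|\xi_I\|\le2^{O(L)},\qquad 2^{-L}I\preceq M(\xi_I)\preceq2^LI.$$
Hence there is one number $\Theta_0=2^{O(L)}$ with two properties. First, $\Phi$ and the polynomial maps in steps 2 and 4 are $\Theta_0$-Lipschitz within distance $1/\Theta_0$ of their exact arguments. Second, steps 2 and 4 and the base case can be evaluated there with error at most $\Theta_02^{-p}$.

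Put $\Theta=(10\Theta_0)^3$, and choose $p=O(L\log n)$ with $2^{-p}\le\Theta^{-4\log_2m-4}$. We claim:

> A call on $2^t$ blocks whose input $\xi$ is within $\Theta^{-2t-2}$ of $\xi_I$ returns $\Phi(\xi)$ with error at most $e_t=\Theta^{t+1}2^{-p}$.

The case $t=0$ is clear. For $t>0$, step 1 has error at most $e_{t-1}$ by induction. The computed input to step 3 is then within $2\Theta_0e_{t-1}$ of its ideal value for $\xi$. Its distance from the input in the exact run is at most
$$2\Theta_0^2\Theta^{-2t-2}+2\Theta_0e_{t-1}\le\Theta^{-2t}.$$
So the induction hypothesis applies to step 3, whose output has total error at most $3\Theta_0^2e_{t-1}$. After step 4 the error is at most $5\Theta_0^3e_{t-1}\le e_t$. This proves the claim.

Enlarging the constant in $p$ covers the rounding of the input and the final multiplication by $B$. ∎

**Proposition 10.** Let $L\ge m\ell$ and let $C$ be $L$-regular. Let $G\in\mathbb C^{n\times s}$, and let $U$ have $n$ columns and at most $2s$ rows. Suppose
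$$\|G\|,\|U\|\le2^L,\qquad\sigma_n(K(G,C)),\ \sigma_n(K(U^T,C^T))\ge2^{-L}.$$
Suppose that $F(z)=U(z-C)^{-1}G$ is given to $O(L\log n)$ bits at all $b_j$ and $c_j$.

Then in $\tilde O(ms^wL)$ bit operations one can compute $\tilde W\in\mathbb C^{n\times s}$, with $O(L)$-bit entries, such that:

- the eigenvalues of $D-\tilde WJ$ match those of $C$ within $2^{-\ell}$;
- $D-\tilde WJ$ has an eigenvector matrix with $\|\tilde V^{\pm1}\|\le2^{O(L)}$.

*Proof.* Let $R$ have block columns $(b_j-C)^{-1}G$, and let $\Psi$ have block rows $U(c_i-C)^{-1}$. We have
$$(z-C)^{-1}=(z^m-C^m)^{-1}\sum_{k<m}z^{m-1-k}C^k,\qquad c_j^m=-1,\quad b_j^m=-2^m.$$
Hence $R=-(2^m+C^m)^{-1}K(G,C)(T\otimes I_s)$, where $T_{kj}=b_j^{m-1-k}$ is a diagonally scaled Fourier matrix. The analogous formula holds for $\Psi^T$. So all $n$ singular values of $R$ and of $\Psi$ lie between $2^{-O(L)}$ and $2^{O(L)}$.

The identity $RD-CR=GJ$ gives
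$$R^{-1}CR=D-WJ,\qquad W=R^{-1}G.$$
This matrix is $O(L)$-regular. By Lemma 6, it suffices to compute $W$ within $2^{-cL}$ for a large constant $c$.

Put $H=\Psi R$ and $M=H^*H$. Thus $M$ is the Gram matrix of the basis $R$ for the form $\Gamma=\Psi^*\Psi$, and $2^{-O(L)}I\preceq M\preceq2^{O(L)}I$. The product $HW=\Psi G$ is the known block column $f=(F(c_i))_i$. Therefore
$$W=M^{-1}H^*f.$$

The resolvent identity gives $(c_i-b_j)H_{ij}=F(b_j)-F(c_i)$, so $H$ is a block Loewner matrix. With the unitary matrix $\Delta=\operatorname{diag}(c_iI)$, this reads
$$\Delta H-HD=X_0Y_0,\qquad(X_0)_i=[-F(c_i),\ I],\qquad(Y_0)_j=\begin{bmatrix}I\\F(b_j)\end{bmatrix}.\tag{4}$$
Multiplying (4) on the left by $H^*$ gives
$$H^*\Delta H-MD=H^*X_0Y_0.$$
Now take the adjoint of (4). Multiply it on the left by $(D^*)^{-1}=D/4$ and on the right by $\Delta H$:
$$\tfrac14DM-H^*\Delta H=\tfrac14DY_0^*X_0^*\Delta H.$$
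Adding the two identities yields
$$\tfrac14DM-MD=\big[H^*X_0,\ \ \tfrac14DY_0^*\big]\begin{bmatrix}Y_0\\X_0^*\Delta H\end{bmatrix}.$$
The inner dimension is $O(s)$. By (2) and (4), both factors and $H^*f$ can be computed from the given values of $F$ in $\tilde O(ms^wL)$ bit operations, losing $O(L)$ bits. Apply Lemma 9, with $L$ enlarged by a constant factor. ∎

## 7. Proof of Theorem 1

Construct $C_0$ as in Section 4. It is kept in implicit form, and one product with a $p$-bit vector, $p\ge\ell$, costs $\tilde O((N+n^{1+\eta})p)$.

Let $s_1$ be the least power of two that is at least $N^{1/(w-1)}$. Choose powers of two
$$s_1>s_2>\dots>s_\kappa=1,\qquad s_k/s_{k+1}\le2n^\eta,\qquad\kappa=O(1).$$
Put $m_k=n/s_k$. Since $w<5/2$, we have $m_1=O(n^{1/3})$. Let $D_k,J_k$ be the matrices of Section 6 for $(m_k,s_k)$.

We construct $O(m_k\ell)$-regular matrices
$$C_k=D_k-W_kJ_k\qquad(1\le k\le\kappa),$$
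storing only $W_k$. Each stage moves the eigenvalues by at most $2^{-\ell}$. The eigenvalues of $C_0$ have modulus at most $1/4$ and gaps at least $n2^{-\ell}$, so the eigenvalue conditions in the definition of regularity persist. The constants in $O(m_k\ell)$ grow from stage to stage, but there are only $O(1)$ stages.

**First stage.** Write $m=m_1$ and $s=s_1$. Choose $G$ by Lemma 7 and $U$ by Lemma 8. Proposition 10 applies to $C_0$ with $L=O(m\ell)$. It needs
$$F(z)=\sum_{t\ge0}z^{-t-1}UC_0^tG$$
to $p=\tilde O(m\ell)$ bits at the $2m$ nodes.

Since $\|C_0\|\le1/4$, the first $O(p)$ terms suffice. For the same reason, rounding errors do not grow under repeated multiplication by $C_0$. Computing these terms costs
$$\tilde O\big(p\cdot s\cdot(N+n^{1+\eta}+n\ell)\cdot p\big)=\tilde O\big(n^{2+\eta}\ell^3N/s_1\big).$$
On each of the two sets of nodes, $z^m$ is constant. So we group the terms by $t\bmod m$ and evaluate by Fourier transforms, at cost $\tilde O(s^2p^2)=\tilde O(n^2\ell^2)$. Proposition 10 then yields $W_1$ at cost
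$$\tilde O(m^2s^w\ell)=\tilde O(n^2s_1^{w-2}\ell).$$

**Later stages.** Let $C=C_k=D-WJ$, with parameters $(m,s)$ and nodes $b_j$. Write $(m',s')=(m_{k+1},s_{k+1})$. Choose fresh $G,U^T\in\mathbb R^{n\times s'}$ by Lemma 7, applied to $C$ and to $C^T$. Proposition 10 applies with parameters $(m',s')$ and $L'=O(m'\ell)$. It remains to evaluate $F$ at the $2m'$ new nodes.

Put $\zeta=e^{\pi\mathrm i/m'}$. The old nodes $b_j$ have the form $2\zeta^a$ with $a$ even. The new nodes are $\zeta^a$ and $2\zeta^a$ with $a$ odd. So $\Omega=(z-D)^{-1}$ has norm $O(m')$ at each new node $z$. The Woodbury identity gives
$$F(z)=U\Omega G-U\Omega W\,(I+J\Omega W)^{-1}J\Omega G,$$
$$(I+J\Omega W)^{-1}=I-J(z-C)^{-1}W.$$
The second formula shows that this $s\times s$ inverse exists and has norm $2^{O(L')}$.

Partition $U$, $G$ and $W$ according to the $m$ old blocks. The four products $U\Omega G$, $U\Omega W$, $J\Omega G$ and $J\Omega W$ are the blocks of
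$$\sum_{j<m}\frac1{z-b_j}\begin{bmatrix}U_j\\I_s\end{bmatrix}[\,G_j\ \ W_j\,].$$
Forming the numerators takes $m$ products of size $O(s)$. Each entry of the sum is then evaluated at all new nodes by two Toeplitz products of length $m'$, because the even and odd powers of $\zeta$ are geometric progressions with the same ratio. Finally, each node needs one inversion and $O(1)$ products of size at most $s$.

All of this runs at precision $\tilde O(L')$. Including Proposition 10, the stage costs
$$\tilde O(m's^wL')=\tilde O\big(n^{2+2\eta}s_k^{w-2}\ell\big).$$

**Last step.** Now $s=1$ and $m=n$, so the blocks $W_j$ are scalars. The characteristic polynomial of $C_\kappa$ is
$$\chi(z)=(z^n+2^n)\Big(1+\sum_j\frac{W_j}{z-b_j}\Big)=z^n+2^n+\sum_{k<n}z^k\sum_jW_jb_j^{n-1-k}.$$
Let $b=2n\ell$. One Fourier transform gives the coefficients within $2^{-b}$. Since $|\chi|\ge2^{-n}$ on the unit circle, Rouché's theorem shows that the rounded polynomial still has all its roots in the unit disc.

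Apply Pan's algorithm. As $\|\chi\|_1\le(3/2)^n$, its output satisfies
$$\prod_j|\lambda-z_j|\le2^{-b+O(n)}\le2^{-n(\ell+2)}$$
at each eigenvalue $\lambda$ of $C_\kappa$. So each eigenvalue has some $z_j$ within $2^{-\ell-2}$. The eigenvalues are $2^{-\ell}$-separated, so this matching is a bijection. The step costs $\tilde O(n^2\ell)$.

**Conclusion.** The $z_j$ match the eigenvalues of $C_0$ within $(\kappa+1)2^{-\ell}\le n2^{-\ell}$. By Section 4, this gives backward error at most $\varepsilon$.

There are $O(1)$ random choices, each failing with probability $O(1/n)$. All word lengths are fixed in advance and the algorithm aborts on overflow, so the time bound always holds. The total cost is
$$\tilde O\Big(n^{2+2\eta}\ell^3\big(N/s_1+s_1^{w-2}\big)\Big)=\tilde O\big(n^{2+2\eta}\ell^3N^{(w-2)/(w-1)}\big).$$
Replacing $\eta$ by $\eta/3$ proves the theorem. ∎

**Proof of Corollary 2.** Take $w$ slightly above $9/4$.

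For (1), run the algorithm with backward error $\varepsilon/(2n)$. By Bauer–Fike, the spectrum of $A+tE$, for $0\le t\le1$, lies in the discs of radius $\|E\|$ about the eigenvalues of $A$. By continuity, each connected component of their union contains equally many eigenvalues of $A$ and of $A+E$. Each component has diameter at most $\varepsilon$. Output the sorted real parts.

For (2), apply (1) to $\begin{bmatrix}0&A\\A^*&0\end{bmatrix}$.

For (3), multiply the computed eigenvalues and use
$$|\det(A+E)/\det A-1|\le(1+\|E\|/\sigma_{\min}(A))^n-1.\qquad∎$$

**Scope.** The algorithm uses $A$ only through products $v\mapsto Av$. It therefore applies to any matrix that can be applied to $p$-bit accuracy in $\tilde O(Np)$ bit operations. It does not compute eigenvectors, and we do not claim that the exponent $11/5$ is optimal.

## References

- [BGKS] J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava, *Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time*, Found. Comput. Math. 23 (2023).
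- [BKM] V. Braverman, A. Krishnan, C. Musco, *Sublinear time spectral density estimation*, arXiv:2104.03461.
- [CEMMR] T. Chen, E. Epperly, R. Meyer, C. Musco, A. Rao, *Does block size matter in randomized block Krylov low-rank approximation?*, SODA 2026.
- [DDH] J. Demmel, I. Dumitriu, O. Holtz, *Fast linear algebra is stable*, Numer. Math. 108 (2007).
- [EGGSV] W. Eberly, M. Giesbrecht, P. Giorgi, A. Storjohann, G. Villard, *Faster inversion and other black box matrix computations using efficient block projections*, ISSAC 2007.
- [FS] M. Forbes, A. Shpilka, *On identity testing of tensors, low-rank recovery and compressed sensing*, STOC 2012.
- [Kel] J. Kelner, *Solving linear systems in $\tilde O(mn\log(\kappa/\epsilon))$ bit operations*, arXiv:2609.38101.
- [Nie] Z. Nie, *Matrix anti-concentration inequalities with applications*, STOC 2022, arXiv:2111.05553.
- [OAI] OpenAI, *An upper bound of 9/4 for the matrix multiplication exponent*, preprint, 2026. See also the exposition by A. Amanov, M. van den Berg and J. Zuiddam, arXiv:2610.30054.
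- [Pan] V. Pan, *Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding*, J. Symbolic Comput. 33 (2002).
- [Pan2] V. Pan, *Structured Matrices and Polynomials: Unified Superfast Algorithms*, Birkhäuser, 2001.
- [PV] R. Peng, S. Vempala, *Solving sparse linear systems faster than matrix multiplication*, SODA 2021, arXiv:2007.10254.
- [Sh] R. Shah, *Hermitian diagonalization and its discontents*, SODA 2025.
- [So] A. Sobczyk, *Deterministic complexity analysis of Hermitian eigenproblems*, arXiv:2410.21550.
- [SSZ] R. Shah, N. Srivastava, E. Zeng, *Sparse pseudospectral shattering*, arXiv:2411.19926.
- [vS] W. D. van Suijlekom, *K-theoretic invariants of the Toeplitz operator system and its dual, and of all graph operator systems*, arXiv preprint, September 2026.
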